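\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\bs}{\boldsymbol}
\newcommand{\GG}{\widetilde\Gamma}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\PCr}{\bs P(\C[x])^r}

\begin{document}

\title[Populations and the Weyl-Kac formula]{Populations of critical points\\ and the Weyl-Kac formula}
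\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count populations of critical points of master functions for an arbitrary symmetrizable Kac-Moody algebra. For any position of the marked points, the number of populations of a given weight, taken with positive multiplicities, is a tensor product multiplicity. For real or generic marked points every population has multiplicity one. This proves a conjecture of Mukhin and Varchenko. For real marked points all populations are real, and their Bethe vectors form an orthogonal basis of singular vectors.

We also show that the flag variety of the Langlands dual algebra is the normalization of a population, and that in indefinite type the two are never isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

Fix a symmetrizable Kac-Moody algebra $\g$ with simple roots $\al_1,\dots,\al_r$ and Weyl group $\W$. Place dominant integral weights $\La_1,\dots,\La_n$, $n\ge1$, at distinct points $z_1,\dots,z_n$ of the complex line. Every element $\beta=\sum l_i\al_i$ with $l_i\in\Z_{\geq0}$ defines a master function $\Phi$, see \eqref{master}, which has $l_i$ variables of color $i$. These functions come from the integral formulas for solutions of the KZ equations \cite{SV}. Their critical points are the solutions of the Bethe equations of the Gaudin model \cite{RV}.

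A critical point is recorded by a tuple of polynomials $\bs y=(y_1,\dots,y_r)$, the roots of $y_i$ being the coordinates of color $i$. Mukhin and Varchenko \cite{MV1} found a procedure which produces new tuples from a critical point, and called the resulting family a population. The weight at infinity of a tuple is $\sum_s\La_s-\sum_i\deg y_i\,\al_i$. A population $P$ has exactly one tuple for which this weight is dominant. We call it the dominant tuple of $P$, and we call its weight the weight of $P$.

It was proved in \cite{MV1} that for $\g=sl_{r+1}$ the number of populations of a given weight is bounded by a tensor product multiplicity. It was conjectured there that for every $\g$ and generic $z_1,\dots,z_n$ the two numbers are equal. We prove this conjecture in a stronger form. To a population $P$ we attach a positive integer $\nu(P)$, its multiplicity, and a vector $\om_P$ in the tensor product of irreducible modules $L=L_{\La_1}\otimes\dots\otimes L_{\La_n}$, its Bethe vector. If the dominant tuple is a critical point, then $\nu(P)$ is its Milnor number.

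\begin{theorem}\label{main}
Let $\La_\infty$ be a dominant integral weight and $M$ the multiplicity of $L_{\La_\infty}$ in $L$.
\begin{enumerate}
\item[$\bullet$] For all distinct $z_1,\dots,z_n$ we have $\sum_P\nu(P)=M$, where $P$ runs over the populations of weight $\La_\infty$. In particular, there are at most $M$ such populations, and there is at least one if $M>0$.
\item[$\bullet$] If $z_1,\dots,z_n$ are real, then there are exactly $M$ populations of weight $\La_\infty$. Each of them is stable under complex conjugation. Their Bethe vectors form a basis in the space of singular vectors of weight $\La_\infty$ in $L$, orthogonal for the Shapovalov form.
\item[$\bullet$] There are exactly $M$ populations of weight $\La_\infty$ for all $(z_1,\dots,z_n)$ in a non-empty Zariski open subset of $\C^n$.
\end{enumerate}
\end{theorem}

Another conjecture of \cite{MV1} identifies a population with the flag variety $G/B=\sqcup_{w\in\W}C_w$ of the Langlands dual algebra. It turns out to be true up to normalization, and false as stated. Write $w\cdot\la=w(\la+\rho)-\rho$.

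\begin{theorem}\label{flag}
Let $P$ be a population of weight $\La_\infty$. Let $P_w\subset P$ be the set of tuples whose weight at infinity is $w^{-1}\cdot\La_\infty$.
\begin{enumerate}
\item[$\bullet$] There is a bijective morphism $\Psi:G/B\to P$ which maps every Bruhat cell $C_w$ isomorphically onto $P_w$. The map $\overline C_w\to\overline P_w$ is the normalization.
\item[$\bullet$] If the Cartan matrix has a component of indefinite type, then the ind-varieties $P$ and $G/B$ are not isomorphic. The same holds if $\g$ is affine, all $\La_s$ are zero, and $P$ contains $(1,\dots,1)$.
\end{enumerate}
\end{theorem}

We do not decide for which other affine populations $\Psi$ is an isomorphism. The two theorems give the following extension of Theorem 1.1 of \cite{MV1}. Closures are taken in the space of tuples of monic polynomials of fixed degrees.

\begin{cor}\label{components}
A master function has critical points only if $\sum_s\La_s-\beta=w^{-1}\cdot\La_\infty$ for some $w\in\W$ and some dominant integral $\La_\infty$. In that case its critical set has at most $M$ connected components, and the closure of each is isomorphic to $C_w$. For given $\La_\infty$ and real $z_1,\dots,z_n$, there is $w_1\in\W$ such that the number of components equals $M$ for all $w\geq w_1$ in the Bruhat order.
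\end{cor}

The restriction on $w$ cannot be dropped. Already for $sl_3$ the dominant tuple may fail to be a critical point for all $z_1,\dots,z_n$, see \cite{MV3} and the example in Section \ref{generic sec}.

In finite type the number of populations was known. It was found for $sl_2$ in \cite{ScV} and for $sl_{r+1}$ in \cite{MTV2}. For any semisimple $\g$ it follows from Rybnikov's theorem on monodromy-free opers \cite{R} and the relation between opers and populations \cite{Fr,MV2}. The proofs in \cite{MTV2,R} use the higher Gaudin Hamiltonians, which are not available for a general Kac-Moody algebra. For general $\g$ the case $n=1$ was settled in \cite{MV4}. Populations for $\widehat{sl}_2$ were recently related to monodromy-free Schr\"odinger operators in \cite{GM}. For $sl_{r+1}$ the reality statement of Theorem \ref{main} is the B.~and M.~Shapiro conjecture, proved in \cite{MTV1}. An appendix to that paper conjectures the reality of critical points for other algebras.

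In finite type a population is isomorphic to the flag variety \cite{MV1,MV2}. For general $\g$ a correspondence between solutions of the Bethe equations and points of flag varieties was described by Frenkel \cite{Fr}. The first part of Theorem \ref{flag} is a version of that correspondence, with a direct proof. The second part shows that the identification of a population with a flag variety, as quoted for instance in \cite{MV4}, cannot be understood as an isomorphism of ind-varieties.

Section \ref{def sec} contains definitions. In Section \ref{flag sec} we prove Theorem \ref{flag}. In Section \ref{local sec} we study tuples near a point where their roots collide.

In Section \ref{Gamma sec} we introduce our main object, the closure $\Ga$ of the graph of $d\ln\Phi$ in the cotangent bundle of the space of tuples. We show that $\Ga$ is smooth and meets the zero section exactly at the members of populations.

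In Section \ref{Bethe sec} we extend the Bethe vector to $\Ga$. This is possible because the boundary divisors of $\Ga$ correspond to the defining relations of $\g$ and of the modules $L_{\La_s}$. We deduce that $\om_P\ne0$.

In Section \ref{count sec} we vary the weights and obtain a product formula for the intersection number of $\Ga$ with the zero section. We identify its factors with the numerators of the Weyl-Kac formula. The argument is modeled on Kac's use of the Casimir operator \cite[Chapter 10]{K}.

The Appendix contains the identities for the weight function used in Section \ref{Bethe sec}.

\section{Master functions and populations}\label{def sec}

\subsection{Kac-Moody algebras}
We follow \cite{K}. Let $A=(a_{ij})$, $a_{ij}=\langle\al_j,\al_i^\vee\rangle$, be the Cartan matrix of $\g=\n_-\oplus\h\oplus\n_+$. The invariant form satisfies $(\la,\al_i)=d_i\langle\la,\al_i^\vee\rangle$ with positive integers $d_i$. Choose $\rho$ with $\langle\rho,\al_i^\vee\rangle=1$ for all $i$. Let $Q_+=\sum\Z_{\geq0}\al_i$, and write $\ga\leq\beta$ if $\beta-\ga\in Q_+$. Set
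\begin{equation}\label{q}
q_\la(\ga)=\tfrac12(\ga,\ga)-(\la+\rho,\ga)=\tfrac12\big(|\la-\ga+\rho|^2-|\la+\rho|^2\big),
\end{equation}
where $|\mu|^2=(\mu,\mu)$.

From now on ``dominant'' means ``dominant integral''. For a dominant $\La$ the weights $w\cdot\La$, $w\in\W$, are distinct, and
\begin{equation}\label{sign}
\langle w\cdot\La+\rho,\al_i^\vee\rangle>0\quad\text{if and only if}\quad s_iw>w .
\end{equation}

We scale the Chevalley generators so that $[e_i,f_i]=d_i\al_i^\vee$. The Shapovalov form $S$ on a module with highest vector $v$ is the symmetric bilinear form for which $S(v,v)=1$ and $e_i$ is adjoint to $f_i$. On a tensor product we take the product of these forms. For dominant $\La$ the form is positive definite on the real span of the vectors $f_{i_1}\cdots f_{i_k}v\in L_\La$, see \cite[Theorem 11.7]{K}.

\subsection{Master functions}
Let $\beta=\sum l_i\al_i\in Q_+$ and $l=\sum l_i$. Give the indices $a=1,\dots,l$ colors $i(a)$ so that color $i$ occurs $l_i$ times, and put $\al^a=\al_{i(a)}$. Denote by $\Sigma$ the group of color preserving permutations. For arbitrary weights $\bs\la=(\la_1,\dots,\la_n)$ the {\it master function} is
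\begin{equation}\label{master}
\Phi=\prod_{a=1}^l\prod_{s=1}^n(t_a-z_s)^{-(\la_s,\al^a)}\prod_{a<b}(t_a-t_b)^{(\al^a,\al^b)} .
\end{equation}
The notation $\bs\La=(\La_1,\dots,\La_n)$ is reserved for dominant weights.

We identify $X_\beta=\C^l/\Sigma$ with the affine space of tuples of monic polynomials $y_i=\prod_{i(a)=i}(x-t_a)$. Let $X_\beta^\circ\subset X_\beta$ be the open set where all $t_a,z_s$ are distinct. A {\it critical point} is a point of $X_\beta$ at which $d\ln\Phi=0$ and none of the differences entering \eqref{master} with non-zero exponent vanishes.

\subsection{Fertile tuples and populations}\label{fertile sec}
We need the notions of \cite{MV1} for holomorphic functions. Let $D$ be an open disc or $\C$. A {\it tuple} on $D$ consists of $r$ holomorphic functions, none identically zero. For two tuples $\bs T$, $\bs y$ set
$$\phi_i=T_i\prod_{j=1}^ry_j^{-a_{ij}} .$$
We say that $\bs y$ is {\it fertile in direction} $i$, with respect to $\bs T$, if the equation
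\begin{equation}\label{wr}
W(y_i,\tilde y_i):=y_i\tilde y_i'-y_i'\tilde y_i=T_i\prod_{j\ne i}y_j^{-a_{ij}}
\end{equation}
has a holomorphic solution $\tilde y_i=y_i\int\phi_i$. The span of $y_i,\tilde y_i$ is then the {\it $i$-th pencil} of $\bs y$. Replacing $y_i$ by a non-zero element of this pencil we get an {\it immediate descendant} of $\bs y$. It has the same $i$-th pencil. A {\it descendant} is the result of finitely many such steps, and being a descendant is an equivalence relation.

A tuple is {\it fertile} if it is fertile in all directions. As in \cite{GM}, it is {\it super-fertile} if all its descendants are fertile. These definitions also apply to germs. Since $D$ is simply connected, a tuple is super-fertile if and only if all its germs are. In that case the descendants of a germ of $\bs y$ are the germs of the descendants of $\bs y$.

A tuple $\bs y$ is {\it generic at} $z$ if, whenever $y_i(z)=0$, this zero is simple and the right hand side of \eqref{wr} does not vanish at $z$. It is {\it generic} if it is generic at all points. A generic tuple is fertile if and only if the functions $\phi_i$ have no residues, that is,
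\begin{equation}\label{bethe}
\frac{y_i''}{y_i'}+\sum_{j\ne i}a_{ij}\frac{y_j'}{y_j}-\frac{T_i'}{T_i}=0\qquad\text{at the zeros of }y_i,\quad i=1,\dots,r.
\end{equation}

For tuples of polynomials, unless stated otherwise, we take
\begin{equation}\label{T}
T_i=\prod_{s=1}^n(x-z_s)^{\langle\La_s,\al_i^\vee\rangle}.
\end{equation}
Then the left hand side of \eqref{bethe} at $t_a$ is $d_i^{-1}\partial\ln\Phi/\partial t_a$. So the critical points are the generic fertile tuples of monic polynomials. They are super-fertile \cite[Section 3]{MV1}; this also follows from Lemma \ref{generic regular} below. Descendants of polynomial tuples are polynomial. A {\it population} is the set of all descendants of a critical point, considered in $\PCr$.

\section{Populations and flag varieties}\label{flag sec}

\subsection{The flag variety}
Let $\g^t=\g(A^t)$ have Chevalley generators $E_i,F_i$ and coroots $H_i$. Thus $[H_j,E_i]=a_{ij}E_i$. Let $U_i$ be an irreducible $\g^t$-module with highest vector $u_i$ such that $H_ju_i=\delta_{ij}u_i$. Let $u_i^*$ be the coefficient of $u_i$ in the weight decomposition. The Kac-Moody group $G$ is generated by the subgroups $G_i\cong SL_2$ which integrate $E_i,F_i,H_i$. The flag variety $G/B$ is the orbit of $([u_1],\dots,[u_r])$ in $\prod\bs P(U_i)$.

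We use the following facts from \cite[Chapters VII and VIII]{Ku}. The Bruhat cell $C_w=BwB/B$ is an affine space of dimension $\ell(w)$, parametrized by a product of one-parameter subgroups. The Schubert variety $\overline C_w=\sqcup_{v\leq w}C_v$ is projective and normal. Any finite union of cells lies in a Schubert variety, and the Schubert varieties define the ind-variety structure. The curves $gG_iB/B$ are called $i$-lines. If $ws_i>w$, then $C_w\sqcup C_{ws_i}$ is a fiber bundle over $C_w$ whose fibers are $i$-lines, and each fiber meets $C_w$ in one point.

\subsection{Descendants of a tuple without zeros}
The next construction amounts to solving the Miura oper of \cite{Fr,MV2} in the modules $U_i$. Let $\bs T,\bs y$ be tuples on a disc $D$, and assume that the $y_i$ have no zeros. Fix $x_0\in D$. Define the operator $Y(x)$ by
$$Y'=\Big(\sum_i\phi_iE_i\Big)Y,\qquad Y(x_0)=1.$$
On a vector of a tensor product of highest weight modules it is given by a finite sum of iterated integrals. It commutes with module homomorphisms, and $Y(u\otimes u')=Yu\otimes Yu'$. For $u\in U_i$ and $g\in G$ set
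$$\psi_i(u)=y_i(x)\,u_i^*(Y(x)u),\qquad \bs y^g=(\psi_1(gu_1),\dots,\psi_r(gu_r)).$$

\begin{prop}\label{no zeros}
The tuple $\bs y$ is super-fertile. Its descendants are the tuples $\bs y^g$, $g\in G$. The $i$-th pencil of $\bs y^g$ is the isomorphic image under $\psi_i$ of the plane spanned by $gu_i$ and $gF_iu_i$.
\end{prop}

\begin{proof}
We claim that
\begin{equation}\label{minor}
W\big(\psi_i(gu_i),\psi_i(gF_iu_i)\big)=T_i\prod_{j\ne i}\psi_j(gu_j)^{-a_{ij}} .
\end{equation}
Consider the vectors
$$v=u_i\otimes F_iu_i-F_iu_i\otimes u_i,\qquad v'=\bigotimes_{j\ne i}u_j^{\otimes(-a_{ij})}.$$
They are singular, and each $H_j$ has the same eigenvalue on both. Integrable highest weight modules are irreducible \cite[Corollary 10.4]{K}. So $v\mapsto v'$ extends to an isomorphism of the modules they generate over $[\g^t,\g^t]$.

The coefficient of $v$ in the first module is the functional $u_i^*\otimes u_i^*E_i$. Since $(u_i^*(Yu))'=\phi_i\,u_i^*(E_iYu)$, the left hand side of \eqref{minor} is $y_i^2\phi_i$ times the coefficient of $v$ in $Ygv$. The right hand side is $y_i^2\phi_i$ times the coefficient of $v'$ in $Ygv'$. This proves \eqref{minor}.

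The group $G_i$ fixes $u_j$ for $j\ne i$ and is transitive on the non-zero vectors of the span of $u_i,F_iu_i$. Hence if the entries of $\bs y^g$ are non-zero, then $\bs y^g$ is fertile, and its immediate descendants in direction $i$ are the tuples $\bs y^{gg'}$, $g'\in G_i$. The proposition follows, since $\bs y^1=\bs y$ and the $G_i$ generate $G$.
\end{proof}

\subsection{Proof of the first part of Theorem \ref{flag}}
Let $P$ be a population, and let $\bs y\in P$ have weight $\la$ at infinity. The rational function $\phi_i$ has degree $k-1$, where $k=\langle\la+\rho,\al_i^\vee\rangle$. It has no residues, so $k\neq0$. Thus the degrees in the $i$-th pencil are $\deg y_i$ and $\deg y_i+k$. They correspond to the weights $\la$ and $s_i\cdot\la$, as in \cite{MV1}. In particular, a tuple $\bs y^0\in P$ with minimal sum of degrees has a dominant weight $\La_\infty$.

Apply Proposition \ref{no zeros} to $\bs y^0$ on a disc without its roots. The functions $\psi_i(gu_i)$ are polynomials, and the vectors $gu_i$ span $U_i$. We get linear maps $\psi_i:U_i\to\C[x]$ and a surjective morphism
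$$\Psi:G/B\to P\subset\PCr,\qquad gB\mapsto(\bs y^0)^g .$$

We show by induction on $\ell(w)$ that $\Psi(C_w)\subset P_w$. Let $ws_i>w$ and $\F\in C_w$. By \eqref{sign}, the number $k$ for $\Psi(\F)$ is positive. So the other points of the $i$-line through $\F$ go to tuples of weight $(ws_i)^{-1}\cdot\La_\infty$, as required. It follows that $\Psi(C_w)=P_w$, and that $\bs y^0$ is the only tuple of dominant weight in $P$. Moreover, $P_w$ is closed in the corresponding space $X_\beta$, being the intersection of $X_\beta$ with the projective variety $\Psi(\overline C_w)$.

Next we construct by induction a regular inverse of $\Psi:C_w\to P_w$. Let $ws_i>w$ and $\bs y\in P_{ws_i}$. Equation \eqref{wr} has a unique solution $\tilde y_i$ of degree less than $\deg y_i$. It is found from a linear system with injective matrix, so it depends regularly on $\bs y$. Replacing $y_i$ by $\tilde y_i$ gives a morphism $P_{ws_i}\to P_w\cong C_w$. Let $gB$ be the image of $\bs y$. Every preimage of $\bs y$ under $\Psi$ lies on the $i$-line through $gB$. On this line there is exactly one preimage. It is obtained by solving $\psi_i(u)=y_i$ in the span of $gu_i,gF_iu_i$, which is again an injective linear system with regular coefficients. This completes the induction.

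Thus $\Psi$ is bijective. The map $\overline C_w\to\overline P_w$ is finite and birational, and $\overline C_w$ is normal. So this map is the normalization. \hfill$\square$

\subsection{Proof of the second part of Theorem \ref{flag}}
The ind-variety structure on $P\subset\PCr$ is defined by the projective varieties $\overline P_w$. Suppose that $P$ is isomorphic to $G/B$. Then every $\overline P_w$ lies in a normal projective subvariety $Z\subset P$. The map $\Psi^{-1}(Z)\to Z$ is a bijective morphism of reduced projective varieties with normal target, so it is an isomorphism. Hence $\Psi$ is an embedding on every Schubert variety. In particular, $d\Psi$ is injective on the union $\mathcal T$ of the Zariski tangent spaces to the Schubert varieties at the point $B$.

The curve $c\mapsto g\exp(cE_j)g^{-1}B$ lies in a Schubert variety. So $\mathcal T$ contains the vector $(Xu_i\bmod u_i)_{i=1}^r$ for $X=\operatorname{Ad}(g)E_j$. The span of all such $X$ is stable under all $\operatorname{ad}E_i$, $\operatorname{ad}F_i$, so it contains $\n_-^t$. We get a linear map $\n_-^t\to\mathcal T$. This map is injective. Indeed, if a non-zero root vector $X\in\n^t_-$ killed all $u_i$, then so would its bracket with any opposite root vector. But one of these brackets is a non-zero combination of the $H_j$ \cite[Theorem 2.2]{K}. Therefore the map
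\begin{equation}\label{dPsi}
\n_-^t\to\C[x]^r,\qquad X\mapsto(\psi_1(Xu_1),\dots,\psi_r(Xu_r)),
\end{equation}
is injective.

Let $\mu=\max_j\langle\La_\infty+\rho,\al_j^\vee\rangle$. For the tuple $\bs y^0$ we have $\phi_j=O(x^{\mu-1})$ at infinity. If $X$ is a root vector of height $-k$, then $\psi_i(Xu_i)/y_i^0$ is a combination of $k$-fold iterated integrals of the $\phi_j$. Hence $\deg\psi_i(Xu_i)\leq\deg y_i^0+k\mu$. So the number of positive roots of $\g^t$ of height at most $k$ is $O(k)$. On the other hand, for a component of indefinite type all lattice points of a non-empty open cone are roots \cite[Theorem 4.3 and Lemma 5.3]{K}. This cone has dimension at least two, which is a contradiction.

In the affine case of the theorem we have $\phi_i=1$ and $Y=\exp((x-x_0)E)$, where $E=\sum E_i$. Use the loop realization of $\g^t$ \cite[Chapters 7 and 8]{K}. Multiplying $E$ by a suitable large negative power of the loop variable, we get a non-zero $X\in\n_-^t$ which commutes with $E$. Then $YXu_i=Xu_i$ for all $i$, so $X$ lies in the kernel of \eqref{dPsi}. This is again a contradiction. \hfill$\square$

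\section{Local theory}\label{local sec}

\subsection{Regular tuples}
Let $\bs T,\bs y$ be tuples of germs at $z$. Choose a dominant weight $\La$ with $\langle\La,\al_i^\vee\rangle=\ord_zT_i$, and set $\ord_z\bs y=\sum_i(\ord_zy_i)\al_i$. We say that $\bs y$ is {\it regular at} $z$ if it has a descendant of order zero. By Proposition \ref{no zeros}, a regular germ is super-fertile. The next lemma is a local analog of an argument in \cite{MV4}.

\begin{lem}\label{type}
Let $\bs y$ be a super-fertile germ and $\ga=\ord_z\bs y$. The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\bs y$ is regular;
\item[(b)] $\La-\ga=w\cdot\La$ for some $w\in\W$;
\item[(c)] $q_\La(\ga)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\phi_i$ has order $k-1$, where $k=\langle\La-\ga+\rho,\al_i^\vee\rangle$. It has no residue, so $k\ne0$. The orders in the $i$-th pencil are therefore $\ord_zy_i$ and $\ord_zy_i+k$. They correspond to the weights $\La-\ga$ and $s_i\cdot(\La-\ga)$. Thus (a) implies (b). By \eqref{q}, (b) implies (c), and (c) passes to descendants.

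Assume (c), and take a descendant whose order $\ga'$ has minimal height. For it all the numbers $k$ are positive, so $\La-\ga'$ is dominant. Then the equality
$$0=-2q_\La(\ga')=(\La+(\La-\ga')+2\rho,\ \ga')$$
forces $\ga'=0$.
\end{proof}

We call $w$ the {\it type} of $\bs y$ at $z$. By the proof and \eqref{sign}, the immediate descendants in direction $i$ have types $w$ and $s_iw$. The longer of these corresponds to the larger order and occurs for exactly one line of the pencil.

\begin{lem}\label{generic regular}
A generic fertile germ is regular.
\end{lem}

\begin{proof}
If $y_i(z)=0$, then $\tilde y_i(z)\ne0$ by \eqref{wr}. If also $y_j(z)=0$ and $j\ne i$, then $a_{ji}=0$, so replacing $y_i$ by $\tilde y_i$ does not change the $j$-th equation \eqref{wr}. Make these replacements for all vanishing entries.
\end{proof}

\begin{lem}\label{limit}
Let $\bs T^k\to\bs T$ and $\bs y^k\to\bs y$ be locally uniform limits of tuples on $D$. If every $\bs y^k$ is super-fertile with respect to $\bs T^k$, then $\bs y$ is super-fertile with respect to $\bs T$. Every immediate descendant of $\bs y$ is a limit of immediate descendants of the $\bs y^k$.
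\end{lem}

\begin{proof}
Choose $x_0$ at which no $y_j$ vanishes. The holomorphic functions $y_i^k\int_{x_0}^x\phi_i^k$ converge locally uniformly off the zeros of $\bs y$. By the maximum principle they converge on $D$. So $\bs y$ is fertile and the last statement holds. Now iterate.
\end{proof}

\subsection{Generic descendants}\label{generic sec}
The arguments of this subsection follow \cite[Sections 3 and 8]{MV1}; see also \cite{GM}.

\begin{lem}\label{general}
Let $\bs y$ be fertile on $D$. Let $K\subset D$ be a set containing only finitely many zeros of $\bs T$ and $\bs y$. For all but finitely many lines of the $i$-th pencil, the corresponding descendant has the following two properties. It is generic at all points of $K$ where $\bs y$ is generic. At the remaining points of $K$ its $i$-th entry has the least order occurring in the pencil.
\end{lem}

\begin{proof}
Take an element of the pencil which has the least order at each zero of $\bs T$ and $\bs y$ in $K$. At these points no order increases, so genericity is preserved. At any other point of $K$ only the new entry can vanish, and its zero is simple by \eqref{wr}.
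\end{proof}

\begin{cor}\label{regular cor}
${}$
\begin{enumerate}
\item[1.] A tuple of polynomials belongs to a population if and only if it is regular at all points of $\C$.
\item[2.] A tuple regular at $z$ is, on a small disc around $z$, a uniform limit of generic fertile tuples with the same $\bs T$.
\end{enumerate}
\end{cor}

\begin{proof}
Members of populations are regular by Lemma \ref{generic regular}. Conversely, let $\bs y$ be regular everywhere and not generic at $z$. Its type $w$ at $z$ is not the identity, so $s_iw<w$ for some $i$. Apply Lemma \ref{general} in direction $i$ with $K=\C$. The total number of zeros at non-generic points decreases. After finitely many steps we reach a generic fertile tuple, that is, a critical point.

In part 2 the tuple is a descendant of a tuple without zeros on some disc $D$ around $z$. Let $K\subset D$ be a closed disc around $z$. By Lemmas \ref{limit} and \ref{general}, the property of being a limit of super-fertile tuples on $D$ which are generic on $K$ passes to immediate descendants.
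\end{proof}

{\bf Example.} (Cf.\ \cite{MV3}.) Let $\g=sl_3$, $\La_1=\La_2=\rho$, $z_1=1$, $z_2=-1$. Then $T_1=T_2=x^2-1$. In the chain
$$(x^2,\ x^2),\qquad(x^3+x,\ x^2),\qquad(x^3+x,\ x^4+1)$$
each pair is an immediate descendant of the previous one, and the last pair is a critical point. Its population has weight $0$. The dominant tuple $(x^2,x^2)$ is not a critical point. It is regular at $0$, and its type is the longest element of $\W$.

\section{The Lagrangian variety of a master function}\label{Gamma sec}

\subsection{The definition}\label{Gamma def}
Let $\bs y\in X_\beta$. Let $p=(p_1,\dots,p_r)$ be holomorphic functions near the roots of $\bs y$. The form $\sum_ap_{i(a)}(t_a)\,dt_a$ defines a covector $[p]$ at $\bs y$. Its value on a tangent vector $\dot{\bs y}$ is minus the sum of the residues of $\sum_ip_i\dot y_i/y_i$ at the roots. This identifies $T^*_{\bs y}X_\beta$ with $\oplus_i\,\C[x]/(y_i)$. In particular, every covector is represented by unique polynomials with $\deg p_i<l_i$.

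Denote by $\Ga_\beta(\bs\la)\subset T^*X_\beta$ the closure of the graph of $d\ln\Phi$ over $X_\beta^\circ$. It is an irreducible variety of dimension $l$. Denote by $\GG_\beta\subset T^*X_\beta\times(\h^*)^n$ the closure of the union of the sets $\Ga_\beta(\bs\la)\times\{\bs\la\}$. It is irreducible of dimension $l+n\dim\h$. For $n=1$ and $z_1=0$ we speak of {\it one-point} varieties, and we write $o=(x^{l_1},\dots,x^{l_r})\in X_\beta$.

Let $\bs y\in X_\beta$ have distinct roots $x_1,\dots,x_k$, and let $\ga_j=\ord_{x_j}\bs y$. Put $\la(x)=\la_s$ if $x=z_s$, and $\la(x)=0$ if $x$ is not a marked point. Near $\bs y$ the space $X_\beta$ is the product of the spaces $X_{\ga_j}$. The function $\ln\Phi$ is the sum of the logarithms of one-point master functions and a holomorphic function. Subtracting the differential of the latter, we get the {\it factorization}
\begin{equation}\label{factor}
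\Ga_\beta(\bs\la)\ \cong\ \prod_{j=1}^k\Ga_{\ga_j}(\la(x_j))
\end{equation}
over neighborhoods of $\bs y$ and $(o,\dots,o)$.

\subsection{Separating weights}
Let $I\subset\{1,\dots,l\}$, $\ga=\sum_{a\in I}\al^a$, and $z\in\C$. We have $\sum_{a<b,\ a,b\in I}(\al^a,\al^b)=q_0(\ga)$. So on the graph of $d\ln\Phi$
\begin{equation}\label{euler}
\sum_{a\in I}(t_a-z)p_{i(a)}(t_a)=q_0(\ga)+\sum_{a\in I}(t_a-z)\Big(\sum_{b\notin I}\frac{(\al^a,\al^b)}{t_a-t_b}-\sum_{s}\frac{(\la_s,\al^a)}{t_a-z_s}\Big).
\end{equation}
By continuity, \eqref{euler} holds at any point of $\GG_\beta$ at which the $t_a$, $a\in I$, differ from the $t_b$, $b\notin I$, and from all $z_s\ne z$. Here we read $(t_a-z)/(t_a-z_s)$ as $1$ if $z_s=z$. Taking for $I$ the set of all $a$ with $t_a=z$, we get
\begin{equation}\label{casimir}
q_{\la(z)}(\ord_z\bs y)=0\qquad\text{for all }(\bs y,[p],\bs\la)\in\GG_\beta\text{ and }z\in\C .
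\end{equation}

Let $\la_\infty=\sum\la_s-\beta$. Following \cite{MV1}, call the pair $(\bs\la,\beta)$ {\it separating} if
$$(2\la_\infty+2\rho+\ga,\ \ga)\ne0\qquad\text{for all }0<\ga\leq\beta .$$
The set $U_\beta$ of such $\bs\la$ is the complement to finitely many hyperplanes in $(\h^*)^n$.

\begin{lem}\label{proper}
${}$
\begin{enumerate}
\item[1.] The variety of all points $(\bs y,0,\bs\la)\in\GG_\beta$ with $\bs\la\in U_\beta$ is finite over $U_\beta$.
\item[2.] If $\la_\infty$ and $\sum\la_s$ are dominant, then $(\bs\la,\beta)$ is separating.
\end{enumerate}
\end{lem}

\begin{proof}
The variety in part 1 is affine, so it suffices to prove properness. Suppose that along a sequence of its points $\bs\la$ converges in $U_\beta$, the roots $t_a$, $a\in I\ne\emptyset$, tend to infinity, and the other roots stay bounded. The limit of \eqref{euler} is
$$0=q_0(\ga)+\Big(\beta-\ga-\sum_s\la_s,\ \ga\Big)=-\tfrac12(2\la_\infty+2\rho+\ga,\ \ga),$$
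which is a contradiction.

In part 2 write $\ga=\sum\theta_il_i\al_i$ with $0\le\theta_i\le1$. We have $(\al_i,\al_j)\le0$ for $i\ne j$, and $2\theta_i\theta_j\le\theta_i^2+\theta_j^2$. Since $\la_\infty+\beta$ and $\la_\infty$ are dominant,
$$(\ga,\ga)\ \geq\ \sum_i\theta_i^2l_i(\al_i,\beta)\ \geq\ -\sum_i\theta_i^2l_i(\al_i,\la_\infty)\ \geq\ -(\ga,\la_\infty).$$
Hence $(2\la_\infty+2\rho+\ga,\ga)\geq(\la_\infty+2\rho,\ga)>0$.
\end{proof}

For a separating pair, $\Ga_\beta(\bs\la)$ meets the zero section in finitely many points. Each has a positive intersection multiplicity \cite[Chapters 7 and 8]{Fu}. Denote the sum of these multiplicities by $N_\beta(\bs\la)$.

\subsection{The case of dominant weights}
Until the end of Section \ref{Bethe sec} we consider $\Ga=\Ga_\beta(\bs\La)$. With $T_i$ as in \eqref{T}, put
$$T_i^p=T_i\exp\Big(d_i^{-1}\int p_i\,dx\Big).$$
By \eqref{bethe}, a generic $\bs y\in X_\beta$ is fertile with respect to $\bs T^p$ near its roots if and only if $d\ln\Phi=[p]$ at $\bs y$. For a tuple $\bs h$ without zeros, set
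$$p^{\bs h}_i=p_i-d_i\sum_ja_{ij}h_j'/h_j .$$
The pairs $(\bs T^p,\bs y\bs h)$ and $(\bs T^{p^{\bs h}},\bs y)$ have the same functions $\phi_i$ up to constant factors. So one of them is fertile, or regular, if and only if the other is.

\begin{prop}\label{description}
The point $(\bs y,[p])$ lies in $\Ga$ if and only if $\bs y$ is regular with respect to $\bs T^p$ at each of its roots.
\end{prop}

\begin{proof}
Let $(\bs y,[p])$ be a limit of points $(\bs y^k,[p+\delta^k])$ of the graph. We may take for $\delta^k_i$ polynomials of degree less than $l_i$ which tend to zero. Apply Lemmas \ref{generic regular} and \ref{limit} on a small disc around a root of $\bs y$. They show that $\bs y$ is super-fertile there. It is regular by \eqref{casimir} and Lemma \ref{type}.

Conversely, let $\bs y$ be regular. By Corollary \ref{regular cor}, on a union of small discs around the roots it is a limit of generic tuples fertile with respect to $\bs T^p$. Write them as $\bs y^k\bs h^k$, where $\bs y^k\in X_\beta$, $\bs y^k\to\bs y$, and $h^k_i\to1$. The points $(\bs y^k,[p^{\bs h^k}])$ lie on the graph of $d\ln\Phi$ over the set where this form is holomorphic. So they lie in $\Ga$, and so does their limit $(\bs y,[p])$.
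\end{proof}

Together with Corollary \ref{regular cor} this gives the following statement.

\begin{cor}\label{zero section}
A tuple $\bs y\in X_\beta$ belongs to a population if and only if $(\bs y,0)\in\Ga$.
\end{cor}

Let $\La_\infty=\sum\La_s-\beta$ be dominant. Then the points of $\Ga$ on the zero section are the dominant tuples of the populations of weight $\La_\infty$. By Lemma \ref{proper} there are finitely many of them. Define the {\it multiplicity} $\nu(P)$ of a population as the intersection multiplicity at its dominant tuple. Thus
\begin{equation}\label{N nu}
N_\beta(\bs\La)=\sum_P\nu(P).
\end{equation}

\subsection{Smoothness}

\begin{theorem}\label{smooth}
For dominant $\La_1,\dots,\La_n$ and any $\beta$, the variety $\Ga$ is smooth.
\end{theorem}

\begin{proof}
By \eqref{factor} it suffices to consider a one-point variety at a point $\xi^0=(o,[p^0])$. We represent covectors by polynomials with $\deg p_i<l_i$, and we integrate from $0$ in the definition of $\bs T^p$. We shall construct a holomorphic retraction of a neighborhood of $\xi^0$ in $T^*X_\beta$ onto $\Ga$.

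By Proposition \ref{description} there is a chain $o=\bs y^0,\bs y^1,\dots,\bs y^k$ of immediate descendants with respect to $\bs T^{p^0}$ such that $\ord_0\bs y^k=0$. Choose $\delta>0$ so that these tuples have no zeros in $0<|x|\leq4\delta$. Rescale their entries so that all the tuples agree at $x=\delta$. Then every step of the chain has the form
$$R_{i,c}:\ y_i\mapsto y_i\Big(1+c\int_\delta^x\phi_i\Big).$$
This step replaces $u=\int_\delta^x\phi_i$ by $u/(1+cu)$, so its inverse is $R_{i,-c}$. Let $R^p$ be the composition of the same $k$ operations, with the same constants $c$, but with the functions $\phi_i$ computed from $\bs T^p$.

Let $\xi=(\bs y,[p])\in T^*X_\beta$ be close to $\xi^0$. Consider the path which goes from $\delta$ to $3\delta$ and then once around the circle $|x|=3\delta$. The tuple $R^p\bs y$ is defined along this path by analytic continuation, and depends holomorphically on $\xi$. Let $\hat{\bs y}$ be its Cauchy integral over the circle. On the disc $|x|<5\delta/2$ the tuple $\hat{\bs y}$ is close to $\bs y^k$, so it has no zeros.

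By Proposition \ref{no zeros}, the tuple $(R^p)^{-1}\hat{\bs y}$ is holomorphic on this disc and regular with respect to $\bs T^p$. It equals $o$ for $\xi=\xi^0$. It depends holomorphically on $\xi$ on the circle $|x|=2\delta$, hence also inside it. By the Weierstrass preparation theorem, for $|x|<\delta$ we have
$$(R^p)^{-1}\hat{\bs y}=\bs y^*\bs h,$$
where $\bs y^*\in X_\beta$, the tuple $\bs h$ has no zeros, and both are holomorphic in $\xi$. Put $\varrho(\xi)=(\bs y^*,[p^{\bs h}])$.

By Proposition \ref{description} we have $\varrho(\xi)\in\Ga$. If $\xi\in\Ga$, then $\bs y$ is super-fertile on $\C$. Hence $R^p\bs y$ is entire, $\hat{\bs y}=R^p\bs y$, and $\varrho(\xi)=\xi$. So $\varrho\circ\varrho=\varrho$, and the germ of $\Ga$ is the fixed point set of $\varrho$. Such a set is smooth by an argument of H.~Cartan. Take $\xi^0$ as the origin and let $\Pi$ be the differential of $\varrho$ there. The map $\chi=\mathrm{id}-\Pi-\varrho+2\Pi\varrho$ has identity differential and satisfies $\chi\circ\varrho=\Pi\circ\chi$. So it identifies the germ of $\Ga$ with the image of $\Pi$.
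\end{proof}

\subsection{The boundary}

\begin{lem}\label{codim}
Let $\La$ be dominant and $\ga=\La-w\cdot\La$. The fiber of the one-point variety $\Ga_\ga(\La)$ over $o$ has codimension at least $\ell(w)$ in $T_o^*X_\ga$.
\end{lem}

\begin{proof}
Consider all pairs of germs $(\bs T,\bs y)$ at $0$ such that $\ord_0T_i=\langle\La,\al_i^\vee\rangle$ and $\bs y$ is regular. Write $\phi_i$ as a monomial times a function $h_i$ with $h_i(0)=1$. Let $J$ be the affine space of jets, of a large fixed order, of tuples $\bs h$ with $h_i(0)=1$. Let $J_v\subset J$ be the set of jets which come from pairs of type $v$. For $v=1$ we have $J_v=J$.

Let $s_iv>v$, let $\bs y$ have type $v$, and put $u=\int_0^x\phi_i$. Replacing $y_i$ by $y_iu$ gives a tuple of type $s_iv$. Up to constant factors, every tuple of that type arises in this way. The function $\phi_j$ is replaced by $\phi_ju^{-a_{ji}}$. This defines a polynomial map $\tau:J\to J$ with $\tau(J_v)=J_{s_iv}$.

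Replacing $y_i$ by $y_i(1+cu)$ preserves the type and the pencil, so it preserves $\tau(\bs h)$. It changes $h_i$ to $h_i(1+cu)^{-2}$, and these jets are distinct for distinct $c$. So all fibers of $J_v\to J_{s_iv}$ are infinite. By induction along a reduced expression, $J_w$ is constructible of codimension at least $\ell(w)$.

Finally, consider the map $J\to T_o^*X_\ga$, $\bs h\mapsto[(d_ih_i'/h_i)_{i=1}^r]$. It is linear and surjective in the Taylor coefficients of the functions $\ln h_i$. By Proposition \ref{description}, the preimage of the fiber of $\Ga_\ga(\La)$ lies in $J_w$.
\end{proof}

\begin{cor}\label{divisors}
Outside a subvariety of codimension two, a point of $\Ga$ either lies over $X_\beta^\circ$ or has exactly one point $z\in\C$ at which some of the $t_a,z_s$ collide. The collision is of one of two kinds:
\begin{enumerate}
\item[(a)] $z=z_s$ and $\ord_z\bs y=(m+1)\al_i$, where $m=\langle\La_s,\al_i^\vee\rangle$;
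\item[(b)] $z$ is not a marked point and $\ord_z\bs y=\al_j+(m+1)\al_i$, where $j\neq i$ and $m=-a_{ij}$.
\end{enumerate}
\end{cor}

\begin{proof}
Consider the points of $\Ga$ with types $v_s$ at the $z_s$ and with $k$ other distinct roots, of types $w_1,\dots,w_k\ne1$. By \eqref{factor} and Lemma \ref{codim}, they form a set of codimension at least $\sum\ell(v_s)+\sum(\ell(w_j)-1)$. This number is zero only over $X^\circ_\beta$. It equals one only if the sole collision has type $s_i$ at a marked point or type $s_is_j$ elsewhere. These are the cases (a) and (b).
\end{proof}

\section{Bethe vectors of populations}\label{Bethe sec}

\subsection{The weight function}\label{weight sec}
Let $V_1,\dots,V_n$ be $\g$-modules with highest weights $\la_s$ and highest vectors $v_s$. An {\it arrangement} $\pi$ is a distribution of $1,\dots,l$ into $n$ ordered lists, some possibly empty. Write the $s$-th list as $(a_1,\dots,a_k)$, and set
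$$\om_\pi=\prod_{s=1}^n\frac1{(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})(t_{a_k}-z_s)},\qquad f_\pi v=\bigotimes_{s=1}^nf_{i(a_1)}\cdots f_{i(a_k)}v_s .$$
The {\it weight function} of \cite{SV} is $\om=\sum_\pi\om_\pi f_\pi v$. It is $\Sigma$-invariant. So is the form
$$\Omega=\frac{dt_1\wedge\dots\wedge dt_l}{\Delta},\qquad\Delta=\prod_{a<b,\ i(a)=i(b)}(t_a-t_b).$$
We consider both on the part of $\Ga$ over $X_\beta^\circ$.

Take $V_s=L_{\La_s}$. We shall also place arbitrary highest weight modules at auxiliary points $z_{n+1},\dots,z_{n+k}$, without changing $\Ga$. Denote the weight function of this larger collection by $\hat\om$.

\begin{prop}\label{extension}
The form $\Omega$ and the function $\om$ extend holomorphically to $\Ga$. The function $\hat\om$ extends holomorphically to the open subset of $\Ga$ where no root is an auxiliary point.
\end{prop}

\begin{proof}
Since $\Ga$ is smooth, it suffices to work near a point of kind (a) or (b) of Corollary \ref{divisors}. In case (b) let $z$ now denote the colliding root of color $j$, which is a holomorphic function near our point. In both cases let $t_1,\dots,t_{m+1}$ be the colliding roots of color $i$. Put $X=x-z$ and
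$$y=\prod_{a=1}^{m+1}(x-t_a)=X^{m+1}+\sigma_mX^m+\dots+\sigma_0 .$$

On the graph we have $y''/y'-m/X=\vartheta$ at the roots of $y$. Here $\vartheta$ collects $p_i/d_i$ and the contributions of the other roots and marked points. It is holomorphic in $X$ near $0$ and in the point of $\Ga$. By Weierstrass division,
$$Xy''-my'=X\vartheta y'+\vartheta_1y$$
with $\vartheta_1$ holomorphic. Compare the coefficients of $X^{k-1}$ for $1\le k\le m$. We see that $k(k-1-m)\sigma_k$ lies in the ideal $(\sigma_0,\dots,\sigma_{k-1})$. Therefore
\begin{equation}\label{sigma}
\sigma_k=\sigma_0b_k,\qquad k=1,\dots,m,
\end{equation}
with holomorphic functions $b_k$ on $\Ga$.

Thus $y=X^{m+1}+\sigma_0b(X)$, where $b(0)=1$. At a root of $y$ we have $y'=X^m(m+1-Xb'/b)$. So the ratio $\sigma_0^m/\operatorname{disc}y$ is bounded, hence holomorphic. Up to a holomorphic factor and the differentials of the other roots, $\Omega$ equals
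$$\frac{d\sigma_0\wedge\dots\wedge d\sigma_m}{\operatorname{disc}y}=\frac{\sigma_0^m}{\operatorname{disc}y}\ d\sigma_0\wedge db_1\wedge\dots\wedge db_m .$$
Hence $\Omega$ is holomorphic.

By Lemma \ref{residue}, the only poles of $\hat\om$ near our point of $\C^l$ are simple poles at $t_a=z$, $a\le m+1$. So $\sigma_0\hat\om$ is holomorphic near the corresponding point of $X_\beta$. Its restriction to $\sigma_0=\dots=\sigma_m=0$ is, up to sign, the iterated residue of $\hat\om$ at these poles. By Lemma \ref{residue} this residue is a weight function in which $v_s$ is replaced by $f_i^{m+1}v_s=0$ in case (a). In case (b) one factor $f_j$ is replaced by $(\operatorname{ad}f_i)^{m+1}f_j=0$. So the coordinates of $\sigma_0\hat\om$ lie in the ideal $(\sigma_0,\dots,\sigma_m)$. By \eqref{sigma}, $\hat\om$ is holomorphic on $\Ga$. The function $\om$ is the case of no auxiliary points.
\end{proof}

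\subsection{Bethe vectors}
Let $P$ be a population with dominant tuple $\bs y\in X_\beta$. Its {\it Bethe vector} $\om_P\in L$ is the value of $\om$ at $\xi_P=(\bs y,0)\in\Ga$. The weight of $\om_P$ is the weight of $P$.

\begin{theorem}\label{vectors}
${}$
\begin{enumerate}
\item[1.] The vector $\om_P$ is singular and non-zero.
\item[2.] If $P\ne P'$, then $S(\om_P,\om_{P'})=0$.
\item[3.] If $\nu(P)>1$, then $S(\om_P,\om_P)=0$.
\end{enumerate}
\end{theorem}

To prove non-vanishing we average over a deformation. For ordinary critical points this idea appears in \cite{MTV3,V2}.

\begin{proof}
We may assume that $P$ and $P'$ have the same weight. Choose $\max l_i$ auxiliary points $z_{n+j}$, distinct from each other, from the marked points, and from the roots of both dominant tuples. The forms $d\ln y_i(z_{n+j})$, $1\le j\le l_i$, are a coframe on $X_\beta$ near these tuples. Let $\ep=(\ep_{ij})\in\C^l$ be the coordinates of a covector in this coframe. Then $\ep$ maps a neighborhood of $\xi_P$ in $\Ga$ onto a neighborhood of $0$ as a finite map of degree $\nu(P)$, and the only preimage of $0$ is $\xi_P$. Call a value of $\ep$ {\it general} if it is a regular value and its fiber lies over $X_\beta^\circ$. The other values lie in a proper analytic subset.

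Put $\ep_{ij}=0$ for $j>l_i$. Choose weights $\eta_j$ which depend linearly on $\ep$ and satisfy $(\eta_j,\al_i)=\ep_{ij}$. Let $\Phi_\ep$ be the master function with the weights $\La_s$ at $z_s$ and $\eta_j$ at $z_{n+j}$. A general fiber consists of critical points of $\Phi_\ep$.

Place at $z_{n+j}$ the Verma module with highest weight $\eta_j$, and identify it with $U(\n_-)$. Then $\hat\om$ and the action of the $f_i$ do not depend on $\ep$. The Shapovalov form $S_\ep$ is polynomial in $\ep$. The form $S_0$ is the pullback of $S$ under the projection onto $L$, and this projection takes $\hat\om$ to $\om$.

Let $\xi\ne\xi'$ be points of $\Ga$ over $X_\beta^\circ$, near $\xi_P$ or $\xi_{P'}$, with the same $\ep$. By Lemma \ref{scalar}, for all $i$ and $u$,
\begin{equation}\label{three}
S_\ep(\hat\om(\xi),f_iu)=0,\qquad S_\ep(\hat\om(\xi),\hat\om(\xi'))=0,\qquad S_\ep(\hat\om(\xi),\hat\om(\xi))=H(\xi),
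\end{equation}
where $H=\det(\partial^2\ln\Phi_\ep/\partial t_a\partial t_b)$. Let $\ep$ tend to $0$ through general values. The first equation shows that $\om_P$ is singular, since $S$ is non-degenerate on $L$. The second gives parts 2 and 3.

It remains to prove that $\om_P\ne0$. On the graph we have
$$\frac{\partial\ln\Phi}{\partial t_a}=\sum_j\frac{\ep_{i(a),j}}{t_a-z_{n+j}} .$$
Differentiate these equations and take their exterior product. By the formula for the Cauchy determinant, $H\,dt_1\wedge\dots\wedge dt_l=h\,\Delta\,d^l\ep$, where $h$ is holomorphic and invertible near $\xi_P$. So the vector valued form
$$\frac{\hat\om}{H}\,d^l\ep=\frac{\hat\om}{h}\,\Omega$$
is holomorphic near $\xi_P$ by Proposition \ref{extension}. The trace of a holomorphic form of top degree under a finite map of manifolds is holomorphic \cite[Chapter 5]{GH}. Hence the function
$$\zeta(\ep)=\sum_{\xi\ \text{near}\ \xi_P,\ \ep(\xi)=\ep}\frac{\hat\om(\xi)}{H(\xi)},$$
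defined for general $\ep$, extends holomorphically to $\ep=0$. By \eqref{three}, $S_\ep(\hat\om(\xi),\zeta(\ep))=1$ for each $\xi$ in this sum. In the limit $S_0(\hat\om(\xi_P),\zeta(0))=1$. So $\om_P\ne0$.
\end{proof}

As in \cite{MTV1}, reality now comes from positivity of the Shapovalov form.

\begin{cor}\label{real}
If $z_1,\dots,z_n$ are real, then every population $P$ is stable under complex conjugation, $\nu(P)=1$, and $S(\om_P,\om_P)>0$.
\end{cor}

\begin{proof}
The variety $\Ga$ and the function $\om$ are defined over $\mathbb R$. So the conjugate population $\bar P$ has the Bethe vector $\overline{\om_P}$. We have $S(\om_P,\overline{\om_P})>0$, since $\om_P\ne0$. Now apply parts 2 and 3 of Theorem \ref{vectors}.
\end{proof}

\section{The number of populations}\label{count sec}

\subsection{Variation of weights}
Now the weights $\bs\la$ are arbitrary. Let $\bs\ga=(\ga_1,\dots,\ga_n)\in Q_+^n$ and $|\bs\ga|=\sum\ga_s$, and assume that $\beta'=\beta-|\bs\ga|\in Q_+$. Adding roots of total weight $\ga_s$ at every $z_s$ gives a closed embedding $\iota:X_{\beta'}\to X_\beta$. Let $Z_{\bs\ga}(\bs\la)\subset T^*X_\beta$ be the preimage of $\Ga_{\beta'}(\bs\la-\bs\ga)$ under the surjection of vector bundles
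\begin{equation}\label{surj}
T^*X_\beta|_{\iota(X_{\beta'})}\to T^*X_{\beta'} .
\end{equation}
For fixed $\bs\la$ these are distinct irreducible varieties of dimension $l$.

The next proposition is similar to Ginsburg's description of characteristic cycles as limits of graphs \cite{Gi}.

\begin{prop}\label{cycle}
There are integers $m(\la,\ga)\geq0$, depending only on $\la\in\h^*$ and $\ga\in Q_+$, with the following property. For all $n$, $\beta$, $\bs\la$ and distinct $z_1,\dots,z_n$, the intersection of $\GG_\beta$ with $T^*X_\beta\times\{\bs\la\}$ is proper, and the intersection cycle is
$$\sum_{\bs\ga}\ \prod_{s=1}^nm(\la_s,\ga_s)\ [Z_{\bs\ga}(\bs\la)] .$$
We have $m(\la,0)=1$ and $m(0,\al_i)=1$. If $q_\la(\ga)\ne0$, then $m(\la,\ga)=0$.
\end{prop}

\begin{proof}
Fix weights $\bs\la^0$ and a point $\bs y\in X_\beta$, and put $\ga_s=\ord_{z_s}\bs y$. Near $\bs y$ we have $X_\beta=\prod_sX_{\ga_s}\times X_{\beta'}$. Write $\ln\Phi$ as a sum of three parts. The first is the sum of the logarithms of the one-point master functions for $(\la_s,\ga_s)$. The second is the logarithm of the master function for $(\bs\la^0-\bs\ga,\beta')$. The remainder is holomorphic near $(\bs y,\bs\la^0)$, and for $\bs\la=\bs\la^0$ it is constant on $\iota(X_{\beta'})$.

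Subtract the differential of the remainder along $X_\beta$. Over a neighborhood of $(\bs y,\bs\la^0)$ this gives simultaneous identifications
\begin{equation}\label{family factor}
\GG_\beta\cong\prod_s\GG_{\ga_s}\times\Ga_{\beta'}(\bs\la^0-\bs\ga),\qquad Z_{\bs\ga}(\bs\la^0)\cong\prod_sT^*_oX_{\ga_s}\times\Ga_{\beta'}(\bs\la^0-\bs\ga).
\end{equation}
Here the $\GG_{\ga_s}$ are one-point varieties, and the first identification respects the projection to $(\h^*)^n$. Hence every point of $\GG_\beta$ over $(\bs y,\bs\la^0)$ lies in $Z_{\bs\ga}(\bs\la^0)$. So the intersection is proper, and its components are among the $Z_{\bs\ga}(\bs\la^0)$.

Define $m(\la,\ga)$ as the coefficient of $T^*_oX_\ga$ in the intersection cycle of the one-point variety $\GG_\ga$ at $\la$. Intersection multiplicities are local analytic invariants and are multiplicative in products. So the formula follows from \eqref{family factor} at a point $\bs y\in\iota(X^\circ_{\beta'})$.

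Clearly $m(\la,0)=1$. For $\ga=\al_i$ the one-point variety is given by $tp=-(\la,\al_i)$, so $m(0,\al_i)=1$. The last statement follows from \eqref{casimir}.
\end{proof}

\begin{cor}
For fixed $z_1,\dots,z_n$ there are integers $N^{\rm gen}_\beta$ such that for all separating pairs $(\bs\la,\beta)$
\begin{equation}\label{conservation}
N^{\rm gen}_\beta=\sum_{\bs\ga}\ \prod_{s=1}^nm(\la_s,\ga_s)\ N_{\beta-|\bs\ga|}(\bs\la-\bs\ga).
\end{equation}
\end{cor}

\begin{proof}
All pairs on the right have the same weight at infinity, so they are separating. By \eqref{surj}, the intersection number of $Z_{\bs\ga}(\bs\la)$ with the zero section is $N_{\beta-|\bs\ga|}(\bs\la-\bs\ga)$. So the right hand side is the intersection number of $\GG_\beta$ with $X_\beta\times\{\bs\la\}$, where $X_\beta$ is the zero section. By Lemma \ref{proper}, the intersection cycle of $\GG_\beta$ with $X_\beta\times U_\beta$ is finite over the smooth connected variety $U_\beta$. Our number is its degree over $U_\beta$, by conservation of number \cite[Chapter 10]{Fu}.
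\end{proof}

\subsection{The product formula}
Define integers $c(\la,\ga)$ recursively by
$$\sum_{0\le\ga'\le\ga}c(\la,\ga')\,m(\la-\ga',\ga-\ga')=\delta_{\ga,0},$$
and form the series $C_\la=\sum_{\ga\in Q_+}c(\la,\ga)e^{-\ga}$. By \eqref{q} we have $q_\la(\ga)=q_\la(\ga')+q_{\la-\ga'}(\ga-\ga')$. So Proposition \ref{cycle} gives
\begin{equation}\label{support}
c(\la,0)=1,\qquad c(0,\al_i)=-1,\qquad c(\la,\ga)=0\quad\text{if }q_\la(\ga)\ne0 .
\end{equation}
We write $[e^{-\beta}]$ for the coefficient of $e^{-\beta}$.

\begin{prop}\label{product}
For every separating pair and all distinct $z_1,\dots,z_n$,
$$N_\beta(\bs\la)=[e^{-\beta}]\ C_0^{1-n}\,C_{\la_1}\cdots C_{\la_n} .$$
\end{prop}

\begin{proof}
Write \eqref{conservation} for the pair $(\bs\la-\bs\ga',\beta-|\bs\ga'|)$, multiply it by $\prod_sc(\la_s,\ga'_s)$, and sum over $\bs\ga'$. We get
$$N_\beta(\bs\la)=[e^{-\beta}]\ N^{\rm gen}\,C_{\la_1}\cdots C_{\la_n},\qquad N^{\rm gen}=\sum_\ga N_\ga^{\rm gen}e^{-\ga}.$$
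To find $N^{\rm gen}$, fix $\beta\ne0$ and take $\bs\la=(k\rho,0,\dots,0)$ with a large integer $k$. This pair is separating, and $c(k\rho,\ga)=0$ for $0<\ga\le\beta$. By \eqref{euler}, on the graph and hence on $\Ga_\beta(\bs\la)$ we have
$$\sum_a(t_a-z_1)p_{i(a)}(t_a)=q_{k\rho}(\beta)\ne0 .$$
So $[e^{-\beta}]\,N^{\rm gen}C_0^{n-1}=N_\beta(\bs\la)=0$. Since $N_0^{\rm gen}=1$, we get $N^{\rm gen}=C_0^{1-n}$.
\end{proof}

\subsection{The Weyl-Kac numerators}
For a dominant $\La$ let
$$K_\La=\sum_{w\in\W}(-1)^{\ell(w)}e^{w\cdot\La-\La} .$$
The Weyl-Kac formula \cite[Theorem 10.4]{K} states that $e^{-\La}\operatorname{ch}L_\La=K_\La/K_0$. The coefficients of the series $K_\La$ also have the properties \eqref{support}.

\begin{lem}\label{vanishing}
Let $\La$ be dominant, $\ga\in Q_+$, and $(\ga,\ga)>2(\La,\ga)$. Then the coefficient of $e^{-\ga}$ is zero both in $K_\La/K_0$ and in $C_\La/C_0$.
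\end{lem}

\begin{proof}
We have $|\La-\ga|^2-|\La|^2>0$. So $\La-\ga$ is not a weight of $L_\La$ \cite[Proposition 11.4]{K}. This is the first statement.

For large $k$, Proposition \ref{product} gives $[e^{-\ga}]\,C_\La/C_0=N_\ga(k\rho,\La)$. Suppose that this number is not zero. By \eqref{N nu} and Theorem \ref{vectors}, the module $L_{k\rho}\otimes L_\La$ has a non-zero singular vector of weight $k\rho+\La-\ga$. Consider a component of this vector with maximal weight in the first factor. It is killed by all $e_i\otimes1$, so it lies in $v_{k\rho}\otimes L_\La$. Then $\La-\ga$ is a weight of $L_\La$, which is a contradiction.
\end{proof}

\begin{theorem}\label{C=K}
For every dominant $\La$ we have $C_\La=K_\La$.
\end{theorem}

\begin{proof}
We compare the coefficients of $e^{-\ga}$ by induction on the height of $\ga$, for all dominant $\La$ at once. Let $\ga\ne0$ and $\delta_\La=[e^{-\ga}](C_\La-K_\La)$. By the induction hypothesis,
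$$[e^{-\ga}]\,(C_\La/C_0-K_\La/K_0)=\delta_\La-\delta_0 .$$
So \eqref{support} and Lemma \ref{vanishing} give two rules:
\begin{enumerate}
\item[(i)] if $(\ga,\ga)\ne2(\La+\rho,\ga)$, then $\delta_\La=0$;
\item[(ii)] if $(\ga,\ga)>2(\La,\ga)$, then $\delta_\La=\delta_0$.
\end{enumerate}
At least one of them applies to any $\La$. It remains to show that $\delta_0=0$.

By (i) we may assume that $(\ga,\ga)=2(\rho,\ga)$. If $\ga$ is a multiple of $\al_i$, then $\ga=\al_i$, and $\delta_0=0$ by \eqref{support}. Otherwise choose $\al_i$ occurring in $\ga$, and take $\La$ with $\langle\La,\al_j^\vee\rangle=\delta_{ij}$. Then $0<(\La,\ga)<(\rho,\ga)$. Both rules apply to this $\La$, so $\delta_0=\delta_\La=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\beta=\sum\La_s-\La_\infty$. If $\beta\notin Q_+$, then $M=0$ and there are no populations of weight $\La_\infty$. Let $\beta\in Q_+$. The pair $(\bs\La,\beta)$ is separating by Lemma \ref{proper}. By \eqref{N nu}, Proposition \ref{product} and Theorem \ref{C=K},
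$$\sum_P\nu(P)=[e^{-\beta}]\ K_0\prod_{s=1}^n\frac{K_{\La_s}}{K_0}=[e^{\La_\infty}]\ K_0\operatorname{ch}L .$$
The module $L$ is a direct sum of modules $L_\mu$ with dominant $\mu$ \cite[Section 10.7]{K}. The only dominant weight occurring in $K_0\operatorname{ch}L_\mu=e^\mu K_\mu$ is $\mu$. So the right hand side equals $M$. This proves the first part.

The second part follows from the first, Corollary \ref{real} and Theorem \ref{vectors}.

For the third part let $\bs z=(z_1,\dots,z_n)$ vary. Over a dense Zariski open set of $\bs z$, the varieties $\Ga$ are the fibers of the closure of the family of graphs. Over a smaller dense Zariski open set, the number of their points on the zero section is constant. This set contains real points, so the constant is $M$. \hfill$\square$

\subsection{Proof of Corollary \ref{components}}
Every critical point lies in a population. So the first statement follows from Theorem \ref{flag}. The critical set is the union of the sets of generic tuples in $P_w$, over the populations $P$ of weight $\La_\infty$. There are at most $M$ varieties $P_w$. They are closed, disjoint, and isomorphic to $C_w$. The generic tuples in $P_w$ form a Zariski open set, which is either empty or connected and dense. This proves the second statement.

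For each $P$ choose $v=v(P)$ such that $P_v$ contains a generic tuple. Let $w_1$ be an upper bound of these finitely many elements, and let $w\geq w_1$. Let $Z\subset\C$ be the finite set of points at which the dominant tuple of $P$ is not generic. The tuples which are generic at all points of $Z$ form a Zariski open subset of $\overline P_w$. It is not empty, since $P_v\subset\overline P_w$. By Lemma \ref{general} and induction on length, the tuples which are generic outside $Z$ are dense in $P_w$. So every $P_w$ contains a generic tuple. For real $z_1,\dots,z_n$ there are $M$ populations, hence $M$ components. \hfill$\square$

\section{Appendix: identities for the weight function}

We use the notation of Section \ref{weight sec}, with arbitrary highest weight modules $V_s$. The results below are known \cite{SV,RV,V1}. They are often stated for simple Lie algebras only, so we include proofs.

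The definition of $\om$ makes sense with any elements $x_a\in\n_-$ in place of $f_{i(a)}$, and with any vectors in place of $v_s$.

\begin{lem}\label{residue}
The poles of $\om$ are simple and lie on the hyperplanes $t_a=t_b$ and $t_a=z_s$. The residue with respect to $t_a$ is the weight function in the remaining variables, with $x_b$ replaced by $[x_a,x_b]$ in the first case, and with $v_s$ replaced by $x_av_s$ in the second.
\end{lem}

\begin{proof}
Only the arrangements in which $a$ and $b$ are neighbors contribute to the first residue. They come in pairs with opposite signs. Only the arrangements in which $a$ ends the $s$-th list contribute to the second.
\end{proof}

\begin{lem}\label{scalar}
Let $t,t'\in\C^l$ represent different critical points of $\Phi$ in $X^\circ_\beta$. Then for all $i$ and all $u\in\otimes_sV_s$,
$$S(\om(t),f_iu)=0,\qquad S(\om(t),\om(t'))=0,\qquad S(\om(t),\om(t))=\det\Big(\frac{\partial^2\ln\Phi}{\partial t_a\partial t_b}(t)\Big).$$
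\end{lem}

\begin{proof}
A {\it forest} $F$ assigns to each index $a$ a parent, which is another index $b$ or a point $z_s$, so that there are no cycles. Let $\wt F$ be the product over $a$ of the numbers $-(\al^a,\al^b)$ or $(\la_s,\al^a)$, respectively. Let $\om_F$ be the product of the functions $1/(t_a-t_b)$ or $1/(t_a-z_s)$. Write $F\prec\pi$ if the parent of every entry $a$ of the $s$-th list of $\pi$ is $z_s$ or an entry to the right of $a$ in that list.

We have
\begin{equation}\label{forest}
\sum_{\pi,\ F\prec\pi}\om_\pi=\om_F .
\end{equation}
Indeed, remove from $F$ a leaf $a$ with parent $b$. Insert $a$ in all positions to the left of $b=a_k$ in a list $(a_1,\dots,a_k,\dots)$. The sum of these insertions multiplies $\om_\pi$ by
$$\frac1{t_a-t_{a_1}}+\sum_{j=1}^{k-1}\Big(\frac1{t_a-t_{a_{j+1}}}-\frac1{t_a-t_{a_j}}\Big)=\frac1{t_a-t_b}.$$
The same computation works if the parent is $z_s$. So \eqref{forest} follows by induction.

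Compute $S(f_\pi v,f_{\pi'}v)$ by moving the factors of $f_\pi$, from left to right, to the other argument. The result is a sum over the $\sigma\in\Sigma$ for which the corresponding lists of $\pi$ and $\sigma\pi'$ have the same entries. An entry $a$ of the $s$-th list contributes the factor $(\la_s-\sum_b\al^b,\al^a)$. Here $b$ runs over the entries which are to the right of $a$ in both $\pi$ and $\sigma\pi'$. The product of these factors is the sum of $\wt F$ over all $F$ with $F\prec\pi$ and $F\prec\sigma\pi'$. By \eqref{forest},
\begin{equation}\label{half}
S(\om(t),f_{\pi'}v)=\sum_{\sigma\in\Sigma}\ \sum_{F\prec\sigma\pi'}\wt F\cdot\om_F(t).
\end{equation}

For the first identity we may take for $u$ a monomial such that $f_iu$ has the weight of $\om$. Then $f_iu$ is the sum of the $n$ vectors $f_{\pi'}v$ obtained by placing a new index $a$ of color $i$ at the left end of one of the lists. Add the corresponding formulas \eqref{half}. For fixed $\sigma$, the index $\sigma(a)$ is a leaf whose parent is arbitrary. The sum over this parent gives the factor $-\partial\ln\Phi/\partial t_{\sigma(a)}=0$.

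Next, \eqref{half}, \eqref{forest} and the matrix-tree theorem give
$$S(\om(t),\om(t'))=\sum_{\sigma\in\Sigma}\sum_F\wt F\cdot\om_F(t)\,\om_F(\sigma t')=\sum_{\sigma\in\Sigma}\det\mathcal H(t,\sigma t'),$$
also for $t'=t$. The matrix $\mathcal H(t,t')$ has the entries
$$\mathcal H_{ab}=\frac{(\al^a,\al^b)}{(t_a-t_b)(t'_a-t'_b)}\quad(a\ne b),\qquad\mathcal H_{aa}=\sum_s\frac{(\la_s,\al^a)}{(t_a-z_s)(t'_a-z_s)}-\sum_{b\ne a}\mathcal H_{ab}.$$
The matrix $\mathcal H(t,t)$ is the Hessian matrix of $\ln\Phi$, and
$$\mathcal H(t,t')\,(t'-t)=\operatorname{grad}\ln\Phi(t')-\operatorname{grad}\ln\Phi(t).$$
So $\det\mathcal H$ vanishes at any two different critical points in $\C^l$. This proves the second and third identities.
\end{proof}

\end{document}
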